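\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{co}{Corollary}[section]
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\lie}{\mathfrak{l}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Hecke operators for curves with marked points]{Compactness of Hecke operators over a local field for curves with marked points}
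\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E57, 22E50, 14D24}
\keywords{Hecke operators, parabolic bundles, momentum map, admissibility, tempered representations}

\begin{abstract}
Let $G$ be a split simple adjoint group over a local field $F$ of characteristic zero. Let $C$ be a curve of genus $g$ with a non-empty set $S$ of marked points such that $2g-2+|S|>0$. We study the Hecke operators acting on square integrable half-densities on the moduli space of parabolic $G$-bundles. First we deduce from the properness of a momentum map that they are compact normal operators, and that each of them has a power of trace class.

Then we show that their common kernel is zero when $S$ contains a rational point. This proves the Compactness Conjecture of Etingof, Frenkel and Kazhdan for such curves, in particular in genus $0$ and $1$, for groups of any rank.

Finally, in genus $0$, we prove that the Hecke operators remain compact when the marked points carry arbitrary irreducible tempered representations of $G(F)$.
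\end{abstract}

\maketitle

\section*{Introduction}

Braverman and Kazhdan \cite{BK1} and Kontsevich \cite{Ko} observed that Hecke operators make sense for curves over a local field. Etingof, Frenkel and Kazhdan \cite{EFK1} built on them an analytic form of the Langlands correspondence. It rests on a conjectural admissibility property: under the Hecke operators, the relevant Hilbert space should decompose discretely and with finite multiplicities.

Let $F$ be a local field of characteristic zero and $G$ a split simple adjoint group over $F$. Let $C$ be a smooth projective curve of genus $g$ over $F$, and $S$ a non-empty reduced divisor with $2g-2+|S|>0$. Let $\HH$ be the Hilbert space of half-densities on the moduli space of $G$-bundles on $C$ with a Borel reduction along $S$. A dominant coweight $\lambda\neq0$ and a point $x\in(C\smallsetminus S)(F)$ give a Hecke operator $H_\lambda(x)$, defined by an integral whose convergence is not obvious. The Compactness Conjecture \cite[Conjecture 1.2]{EFK1} asserts that

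\smallskip
(i) the $H_\lambda(x)$ extend to commuting compact normal operators on $\HH$,

(ii) the adjoint of $H_\lambda(x)$ is $H_{-w_0\lambda}(x)$,

(iii) the intersection of their kernels is zero.
\smallskip

Theorem \ref{th:compact} proves (i) and (ii), and shows in addition that a power of $H_\lambda(x)$ is of trace class. Theorem \ref{th:kernel} proves (iii) when $S$ contains a point of $C(F)$, even with $\lambda$ fixed.

In \cite{EFK3} the problem is extended by attaching unitary representations to the marked points. In genus $0$ it becomes a branching problem. The multiplicity spaces in a tensor product of tempered representations of $G(F)$ are in general infinite dimensional, and Hecke operators act on them. Theorem \ref{th:tempered} says that these operators are compact for all irreducible tempered representations, supercuspidal ones included.

Let us recall what is known for curves with marked points. For $G=PGL_2$, $C=\mathbb{P}^1$ and $|S|\geq4$, the conjecture is proved in \cite{EFK2}. Twists by principal series are treated in \cite{EFK3}, and wild ramification in \cite{KW}. Klyuev \cite{Kl} settled the case of $PGL_2$ on a complex curve of genus one, and Kazhdan and Polishchuk \cite{KP} applied the genus $0$ operators to Schwartz half-densities. These works rely on explicit formulas for $PGL_2$. We know of no earlier general result with marked points in higher rank.

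Our use of a momentum map is suggested by a theorem of Maktouf and Torasso \cite[Theorem 3.1]{MT}. It says that an anisotropic torus is admissible in the Weil representation if and only if its momentum map vanishes only at the origin, or equivalently is proper. Their proof rescales a sequence violating admissibility and obtains a limit vector which the momentum map forbids. Our setting is analogous, with the Hitchin map as momentum map. It vanishes only at the origin above a generic bundle, hence is proper there (Proposition \ref{pr:proper}). This is a form of the isotropy of the global nilpotent cone \cite{La,Gi}; see also \cite{PP}. The rescaled limit of a sequence violating compactness is a valuation on the Hecke correspondence, of a kind that we call critical. Properness rules out every non-trivial critical valuation (Theorem \ref{th:critical}).

In low genus the cotangent space of the moduli space is too small for this argument. For $PGL_3$ and three points on $\mathbb{P}^1$ it is only a line. We therefore use all Higgs fields whose residues lie in the Borel subalgebras. Lemma \ref{lem:higgs} shows that they are controlled as well as cotangent vectors are.

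The article is organized as follows. Section \ref{s1} defines the operators and Section \ref{s2} studies the momentum map. In Section \ref{s3} we express the Hecke kernel by logarithmic forms and study critical valuations. The formula is modelled on Sklyanin's separated variables \cite{Sk}, and the size of a form at a valuation is measured as in Temkin \cite{Te}. Section \ref{s4} proves the conjecture. For (iii) we let $x$ tend to a marked point, as proposed in \cite{EFK1}. Section \ref{s5} treats tempered representations. Two appendices contain lemmas on valued fields and on loop groups. We do not consider positive characteristic or the description of the spectrum by opers, and we do not prove an analogue of (iii) in the setting of Section \ref{s5}.

\section{Generalities}\label{s1}

\subsection{}\label{1.1}
Let $F,G,C,S$ be as in the introduction, with $C$ geometrically connected. Let $|\cdot|$ be the module of $F$ and $k$ an algebraic closure of $F$. We fix opposite Borel subgroups $B=TN$ and $B^-=TN^-$, and denote Lie algebras by gothic letters. We write $(\,,\,)$ for the Killing form and $2\rho$ for the sum of the positive roots.

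Let $\Bun$ be the stack of $G$-bundles on $C$ with a $B$-reduction along $S$. Its components are geometrically irreducible and indexed by $\pi_1(G)$. The generic bundle of each component has no non-trivial automorphism \cite[\S1.1]{EFK1}. So $\Bun$ has a dense open substack $X$ which is a smooth variety. Then $\HH$ is the space of square integrable half-densities on $X(F)$. It does not depend on the choice of $X$.

We use the following facts. Here $\Gr^\lambda$ is the orbit attached to a dominant coweight $\lambda$ in the affine Grassmannian. It has dimension $\langle2\rho,\lambda\rangle$.

(a) Over an algebraically closed field, a $G$-bundle on $C$ is trivial outside any given point \cite{DS}.

(b) The closure of $\Gr^\lambda$ is the union of the $\Gr^\mu$ with $\mu\leq\lambda$. It is normal and Gorenstein, its singularities are canonical, and its boundary has codimension at least $2$. The convolution of $\Gr^\lambda$ and $\Gr^\mu$ is birational to $\Gr^{\lambda+\mu}$. See \cite{Fa}, \cite{BK1} and \cite[\S5.2]{BK2}.

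\subsection{}\label{1.2}
Let $L\supset k$ be algebraically closed and $E\in\Bun(L)$. At $w\in C(L)$ we use a local coordinate $t=z-z(w)$ with $z\in k(C)$. A \emph{frame} of $E$ is a section over $L(C)$, called rational, or over $L((t))$. It is \emph{regular} at $w$ if it extends to $L[[t]]$ and, in case $w\in S$, its value lies in the $B$-reduction.

A $k$-derivation $D$ of $L$ extends to $L(C)$ by killing $k(C)$, and to $L((t))$ by continuity. It preserves $L[[t]]$, and $Dt=-D(z(w))$. For frames $e$ and $e'=e\gamma$, let $\theta(e,e')(D)$ be the section of $\ad E$ equal to $D\gamma\,\gamma^{-1}$ in the frame $e$. One has
\[
\theta(e,e'')=\theta(e,e')+\theta(e',e'').
\]

\subsection{}\label{1.3}
A \emph{dominant divisor} is a finite sum $\lambda=\sum\lambda_x\,x$, where $x\in(C\smallsetminus S)(k)$ and the $\lambda_x$ are dominant coweights. We put $\lambda^*=-w_0\lambda$ and $r=\sum\langle2\rho,\lambda_x\rangle$. Let $Z_\lambda$ be the stack of pairs $(E_1,E_2)$ in $\Bun$, identified outside $\supp\lambda$, such that at each $x$ there is a regular frame $\tilde e_x$ of $E_1$ with $\tilde e_xt^{\lambda_x}$ regular for $E_2$. Let $p_1,p_2$ be its two projections.

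Let $Z$ be a component of $Z_\lambda$, lying over the components $X_1,X_2$ of $X$. From now on $L$ is an algebraic closure of $k(Z)$, and $L_i\subset L$ is the algebraic closure of $k(X_i)$. We write $(E_1,E_2)$ for the generic pair.

By (a) and weak approximation, we may choose rational frames $e$ of $E_1$ over $L_1$ and $e'$ of $E_2$ over $L_2$, both regular on $S\cup\supp\lambda$. We write $e'=e\gamma$. For $s\in S$ we have $\gamma(s)\in B(L)$, and we denote by $\tau_s$ its image in $T(L)$. Sections of $\ad E_1$ are written in the frame $e$.

Let $V_i$ be the space of $L_i$-derivations of $L$. Let $\pp_i$ be the sum, over $x\in\supp\lambda$, of the lattices of sections of $\ad E_i$ over $L[[t]]$. The maps
\[
D\mapsto(\theta(e,\tilde e_x)(D))_x\ \text{ on }V_1,\qquad
D\mapsto(\theta(e',\tilde e_x)(D))_x\ \text{ on }V_2
\]
identify $V_i$ with $\pp_i/(\pp_1\cap\pp_2)$. For $A\in\pp_1$, let $D_A\in V_1$ be the corresponding derivation. If $A$ is defined over $L_1$, then $D_A$ is the infinitesimal action of $A$ on $\prod\Gr^{\lambda_x}$. Hence $[D_A,D_{A'}]=-D_{[A,A']}$ for such $A,A'$.

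\subsection{}\label{1.4}
Choose $\eta\in H^0(C,\omega_C(S))$ with no zero on $\supp\lambda$. The pairing
\[
\beta(a,b)=\sum_{x\in\supp\lambda}\Res_x\,(a,b)\,\eta,\qquad a\in\pp_1,\ b\in\pp_2,
\]
is perfect on $V_1\times V_2$, as one sees in the frames $\tilde e_x$. We fix once and for all a non-zero cotangent vector $\epsilon_x$ at each point of $C(k)$, in a Galois equivariant way. Then
\[
\kappa=\kappa_\lambda=\det\beta\cdot\prod_x\big(\epsilon_x/\eta(x)\big)^{\langle2\rho,\lambda_x\rangle}
\]
does not depend on $\eta$. The same formula applies at every point of $Z_\lambda$ and trivializes the product $\omega_{p_1}\otimes\omega_{p_2}$ of the relative canonical bundles.

When $\lambda$ is defined over $F$, we define the Hecke operator $H_\lambda$ by
\begin{equation}\label{eq:H}
\langle H_\lambda\Phi,\Psi\rangle=\int_{Z_\lambda(F)}p_2^*\Phi\cdot\overline{p_1^*\Psi}\cdot|\kappa|^{1/2}.
\end{equation}
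For a coweight $\lambda$ and a rational point $x$, we write $H_\lambda(x)=H_{\lambda x}$.

The definition in \cite{EFK1} uses a trivialization of the same line bundle, due to Beilinson and Drinfeld. By (a) and (b), regular functions on $Z_\lambda$ are locally constant. So the two definitions agree up to normalization and the order of the two projections.

\begin{lem}\label{lem:conv}
The exchange of $E_1$ and $E_2$ takes $\kappa_\lambda$ to $\pm\kappa_{\lambda^*}$. Under the birational map $Z_\lambda\times_{\Bun}Z_\mu\dashrightarrow Z_{\lambda+\mu}$, one has $\kappa_{\lambda+\mu}=\pm\kappa_\lambda\otimes\kappa_\mu$.
\end{lem}
\begin{proof}
The first assertion is clear. For a generic triple $(E_1,E_2,E_3)$ there are regular frames $\tilde e_x$, $\tilde e_xt^{\lambda_x}$, $\tilde e_xt^{\lambda_x+\mu_x}$. Hence $\pp_1\cap\pp_3\subset\pp_2\subset\pp_1+\pp_3$. The derivations fixing $(E_1,E_2)$ form the subspace
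\[
(\pp_1\cap\pp_2)/(\pp_1\cap\pp_3)=\pp_2/(\pp_2\cap\pp_3).
\]
On it, the pairing for $(E_1,E_3)$ is the pairing for $(E_2,E_3)$. The symmetric statement holds for the derivations fixing $(E_2,E_3)$. So $\beta$ is block triangular, with the two smaller pairings as diagonal blocks.
\end{proof}

Let $\hat X\to X$ be the torsor of trivializations of the $B$-reductions along $S$, and let $\hat Z$ be the corresponding torsor over $Z$.

\begin{lem}\label{lem:dom}
Let $\lambda\neq0$. For large $n$, the component of $\hat Z_{n(\lambda+\lambda^*)}$ over $X_1$ dominates $\hat X_1\times\hat X_1$.
\end{lem}
\begin{proof}
Put $\mu=\lambda+\lambda^*$. For $x\in\supp\lambda$, the coweight $\mu_x$ is a sum of simple coroots in which all of them occur. By (b), the closures of the images of the $\hat Z_{n\mu}$ form an increasing sequence of irreducible closed sets. This sequence is stationary.

Fix $x\in\supp\lambda$. The map $G(k[C\smallsetminus x])\to G(k)^S$ is onto, because $G(k)$ is generated by root subgroups. So by (a), any two $k$-points of $\hat X_1$ are isomorphic outside $x$. Their relative position at $x$ lies in the coroot lattice, hence is $\leq n\mu_x$ for some $n$. Thus the union of the sequence is everything.
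\end{proof}

\section{The momentum map of a generic bundle}\label{s2}

\subsection{}\label{2.1}
Let $\mathbf{H}$ be the $L_1$-space of sections $\varphi$ of $\ad E_1\otimes\omega_C(S)$ whose residues lie in $\mathfrak{b}$. We call them Higgs fields. Let $\res_s\varphi\in\mathfrak{t}\otimes L_1$ be the residue at $s$ modulo $\mathfrak{n}$. For a $k$-derivation $D$ of $L$, put
\begin{equation}\label{eq:flat}
\varphi^\flat(D)=\sum_{w\in C(L)}\Res_w\big(\varphi,\theta(e_0,e_w)(D)\big).
\end{equation}
Here $e_0$ is a rational frame, $e_w$ is a frame of $E_1$ regular at $w$, and $e_w=e$ for $w\in S$. The sum does not depend on the other $e_w$, nor, by the residue theorem, on $e_0$. Choosing the frames over $L_1$, we see that $\varphi^\flat\in\Omega_{L_1/k}$.

On the fields whose residues lie in $\mathfrak{n}$, the map $\varphi\mapsto\varphi^\flat$ is the usual identification with the cotangent space of $X_1$ given by Serre duality. As $E_1$ has no automorphism, all values of the $\res_s\varphi$ occur. So we have an isomorphism
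\begin{equation}\label{eq:iso}
\mathbf{H}\simeq\Omega_{L_1/k}\oplus(\mathfrak{t}\otimes L_1)^S,
\end{equation}
and $\dim\mathbf{H}=(g-1)\dim G+|S|\dim B$.

\begin{lem}\label{lem:higgs}
For $\varphi\in\mathbf{H}$ and $D\in V_2$, one has
\[
\beta(D_{\varphi/\eta},D)=\varphi^\flat(D)+\sum_{s\in S}\big(\res_s\varphi,\ D\log\tau_s\big).
\]
\end{lem}
\begin{proof}
In \eqref{eq:flat}, take $e_0=e'$, and $e_x=\tilde e_x$ for $x\in\supp\lambda$. These points contribute $\beta(D_{\varphi/\eta},D)$. A point $s\in S$ contributes $-(\res_s\varphi,D\log\tau_s)$. At any other point we may take for $e_w$ either $e'$ or a regular frame of $E_2$ defined over $L_2$, and the contribution is zero.
\end{proof}

\subsection{}\label{2.2}
Let $d_i$ be the degrees of the basic invariant polynomials on $\g$. These polynomials define the Hitchin map, which is our momentum map:
\[
\mathbf{h}:\mathbf{H}\longrightarrow\mathbf{A}=\bigoplus_iH^0\big(C,\omega_C(S)^{d_i}\big)\otimes L_1.
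\]
By the Riemann--Roch theorem, each summand has dimension at least $2$, and $\dim\mathbf{A}=\dim\mathbf{H}$.

\begin{lem}\label{lem:liouville}
Suppose that the residues of $\varphi$ lie in $\mathfrak{n}$. Then $\varphi^\flat$ is a $\mathbb{Q}$-linear combination of forms $p\,d(z(w))$, where $w\in C(L_1)\smallsetminus S$ and $p\,dz$ is an eigenvalue of $\ad\varphi$ at $w$.
\end{lem}
\begin{proof}
We work over $L_1$, with frames of the vector bundle $\ad E_1$ and the trace form. Fix an integer $m$ larger than the heights of the roots. Choose a finite cover $\tilde C\to C$ whose ramification indices above $S$ are divisible by $m$, and on which $\ad\varphi$ is upper triangular in some rational frame $e_0$. By the residue theorem on $\tilde C$,
\[
\deg(\tilde C/C)\,\varphi^\flat(D)=\sum_{\tilde w}\Res_{\tilde w}\tr\big(\ad\varphi\cdot\theta(e_0,e_w)(D)\big).
\]
At a point $\tilde w$ over $w$, take a coordinate $u$ with $u^n=t$.

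Suppose that $w\notin S$. Write $e_w=e_0bh$, with $b$ upper triangular and $h$ invertible over $L_1[[u]]$. The derivation $D$ maps $L_1[[u]]$ into $u^{1-n}L_1[[u]]$, while $dt=nu^{n-1}du$. So $h$ contributes no residue. Let $p_i\,dt$ be the diagonal entries of $\ad\varphi$. The contribution of $b$ is
\[
\Res\sum_ip_i\,D\log b_{ii}\,dt=-\sum_i\operatorname{ord}_u(b_{ii})\,p_i(\tilde w)\,D(z(w)).
\]

If $w\in S$, then $Du=0$. So we may replace $e_w$ by $e_w\,t^{-\rho^\vee/m}$ without changing $\theta$. In the new frame $\ad\varphi$ is a regular form on $\tilde C$, and the same computation gives zero.
\end{proof}

\begin{pr}\label{pr:proper}
(i) One has $\mathbf{h}^{-1}(0)=\{0\}$. The map $\mathbf{h}$ is finite and surjective.

(ii) Let $v$ be a valuation of $L_1$, trivial on $k$, with ring $\OO_1$. Let $f\in L_1^\times$ with $v(f)\neq0$, and let $\varphi$ correspond to $(\dlog f,0)$ under \eqref{eq:iso}. Then for some $j$, the $j$-th coefficient of the characteristic polynomial of $\ad\varphi$ does not lie in $H^0(C,\omega_C(S)^j)\otimes\OO_1$.
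\end{pr}
\begin{proof}
(i) If $\mathbf{h}(\varphi)=0$, then $\varphi$ and its residues are nilpotent. Lemma \ref{lem:liouville} gives $\varphi^\flat=0$, so $\varphi=0$. A map with homogeneous components which vanishes only at the origin is finite. It is onto because the dimensions agree.

(ii) Suppose the contrary, and consider a term $p\,d(z(w))$ of Lemma \ref{lem:liouville}. It does not depend on $z$, so we choose $z$ regular and \'etale at the reduction of $w$ modulo the maximal ideal of $\OO_1$. If this reduction is not in $S$, then $p$ and $z(w)$ lie in $\OO_1$.

If the reduction is $s\in S$, take $z(s)=0$. The residue of $\varphi$ at $s$ is nilpotent, so the $j$-th coefficient has a pole of order at most $j-1$. Hence $p\,z(w)\in z(w)^{1/d}\OO_1$, where $d=\dim\g$. The term then lies in $\OO_1\,d(z(w)^{1/d})$.

Thus $\dlog f\in\OO_1\,d\OO_1$, which contradicts Lemma \ref{lem:A} (iii).
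\end{proof}

\subsection{}\label{2.3}
\begin{pr}\label{pr:gen}
Let $\lie$ be the Lie algebra over $L_1$ generated by the $\varphi/\eta$, $\varphi\in\mathbf{H}$. Then $\lie$ spans $\g\otimes L_1(C)$ over $L_1(C)$, and it has infinite dimension over $L_1$.
\end{pr}
\begin{proof}
Let $W$ be the Weyl group. For almost all $y\in C(L_1)$, evaluation at $y$ gives a linear surjection $\mathrm{ev}_y:\mathbf{A}\to\mathfrak{t}/W$. Suppose that $\lie$ does not span. Then for almost all $y$, the values $(\varphi/\eta)(y)$ lie in a maximal proper subalgebra $\mathfrak{q}_y$ of $\g$.

This subalgebra is its own normalizer, hence is algebraic. It maps onto $\mathfrak{t}/W$ because $\mathbf{h}$ is onto, so it has maximal rank. The Weyl group $W_y$ of its Levi quotient misses some reflection of $W$. Therefore $\mathfrak{t}/W_y\to\mathfrak{t}/W$ is branched along a hypersurface $\delta_y$.

Now $\mathbf{h}$ factors through $\mathbf{A}\times_{\mathfrak{t}/W}\mathfrak{t}/W_y$, which is an affine space of the same dimension as $\mathbf{H}$. So the branch locus of the finite map $\mathbf{h}$ contains $\mathrm{ev}_y^{-1}(\delta_y)$. The summands of $\mathbf{A}$ have dimension at least $2$. Hence there is an infinite set of points $y$ such that $(\mathrm{ev}_y,\mathrm{ev}_{y'})$ is onto for any two of them. No two of the corresponding hypersurfaces $\mathrm{ev}_y^{-1}(\delta_y)$ have a common component. This is impossible, since the branch locus is a proper closed subset.

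If $\lie$ were finite dimensional, each $\ad(\varphi/\eta)$ would be annihilated by a polynomial with coefficients in $L_1$. Then $(\varphi,\varphi)$ would always be a constant multiple of $\eta^2$, which contradicts the surjectivity of $\mathbf{h}$.
\end{proof}

\section{Momentum map and critical valuations}\label{s3}

\subsection{}\label{3.1}
Since $\gamma(s)\in B$ for $s\in S$, the rational map $\gamma$ takes its generic value in the big cell $BN^-$. Let $I$ be the finite set of points $w\notin S\cup\supp\lambda$ at which $e$ or $e'$ is not regular, or at which $\gamma(w)\notin BN^-$. For $w\in C(L)$, let $w^*\eta\in\Omega_{L/k}$ be the pullback of $\eta$.

\begin{pr}\label{pr:log}
There exist $y_w\in L^\times$, $w\in I$, such that for $D_1\in V_1$ and $D_2\in V_2$,
\begin{equation}\label{eq:log}
\begin{split}
2\beta(D_1,D_2)={}&\sum_{s\in S}\Res_s(\eta)\,\big(D_1\log\tau_s,D_2\log\tau_s\big)\\
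&+\sum_{w\in I}(w^*\eta\wedge\dlog y_w)(D_1,D_2).
\end{split}
\end{equation}
\end{pr}
\begin{proof}
We use the area of a polygon of frames, defined in Appendix \ref{apB}.

For each $w$, put $e_w=e$ if $e$ is regular at $w$. Otherwise $w\in C(L_1)$, and by the Iwasawa decomposition we choose a regular frame $e_w\in eB(L_1((t)))$. Define $e'_w$ likewise for $E_2$. Then
\[
\theta(e,e_w)(D_1)=0,\qquad\theta(e',e'_w)(D_2)=0.
\]
For $w\notin\supp\lambda$ put $\tilde e_w=e_w$ and $\lambda_w=0$. Consider the polygon
\[
P_w=(e,\ e_w,\ \tilde e_w,\ \tilde e_wt^{\lambda_w},\ e'_w,\ e').
\]
Note that $\theta(\tilde e_w,\tilde e_wt^{\lambda_w})=0$. Let $a_i$, $b_i$, $c_i$ be the values on $D_i$ of $\theta(e_w,\tilde e_w)$, $\theta(\tilde e_w,e'_w)$, $\theta(e,e')$. Expanding the definition gives
\[
\Area(P_w)(D_1,D_2)=(a_1,a_2)+(b_1,b_2)+2(a_1,b_2)-(c_1,c_2).
\]

We multiply by $\eta$ and sum the residues over $w$. The function $(c_1,c_2)$ is rational, so it contributes $0$. The $a_i$ are regular for $E_1$ and the $b_i$ for $E_2$. So the other terms contribute only on $\supp\lambda$ and on $S$. On $\supp\lambda$, the elements $a_1$ and $-b_2$ represent $D_1$ and $D_2$, and we get $-2\beta(D_1,D_2)$. On $S$ we have $a_i=0$ and $b_i=D_i\gamma\,\gamma^{-1}$, and we get the first sum in \eqref{eq:log}.

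We now compute the same total in a second way. Write $\gamma=bn$ with $b\in B$ and $n\in N^-$, and add the vertex $eb$ at the end of every $P_w$. This adds the area of the rational triangle $(e,e',eb)$, so the total is unchanged.

At $s\in S$ the new area is regular and vanishes at $s$, because $n(s)=1$. So it gives no residue. At the other points, Lemma \ref{lem:B} shows that the residue has the form $-w^*\eta\wedge\dlog y_w$. It vanishes on $\supp\lambda$, where $w^*\eta=0$. It also vanishes at the remaining points outside $I$, where all the vertices are regular.
\end{proof}

\subsection{}\label{3.2}
In the rest of this section, valuations are real valued and trivial on $k$. Let $v$ be a valuation of $L$, with ring $\OO$ and maximal ideal $\mm$. Let $\Omega_i\subset V_i^*$ be the $\OO$-module generated by the $\dlog f$, $f\in L^\times$. Since $\eta$ has only simple poles, each $w^*\eta$ is an $\OO$-combination of such forms. So Proposition \ref{pr:log} gives
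\begin{equation}\label{eq:int}
\beta\in\Omega_1\otimes\Omega_2.
\end{equation}

\begin{defi}
The valuation $v$ is critical if $\Omega_1$ and $\Omega_2$ are free and $\kappa$ generates $\det\Omega_1\otimes\det\Omega_2$.
\end{defi}

By Lemma \ref{lem:A} (i), both \eqref{eq:int} and this definition may equally be read on the function field of $Z$. The trivial valuation is critical. The aim of this section is the converse.

\begin{theo}\label{th:critical}
Let $\lambda\neq0$. Every critical valuation of $L$ is trivial.
\end{theo}

A derivation $D$ is called \emph{monotone} if $v(Df)\geq v(f)$ for all $f$. The bracket of two monotone derivations is monotone.

\begin{lem}\label{lem:monotone}
Let $v$ be critical, and put $\OO_1=\OO\cap L_1$. Let $\lie_v$ be the Lie algebra over $\OO_1$ generated by the $\varphi/\eta$, where $\varphi$ corresponds under \eqref{eq:iso} to $(\dlog f,\xi)$ with $f\in L_1^\times$ and $\xi\in\mathfrak{t}(k)^S$. Then $D_A$ is monotone for all $A\in\lie_v$, and $L_1\lie_v=\lie$.
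\end{lem}
\begin{proof}
The monotone elements of $V_1$ form the dual of $\Omega_1$. As $v$ is critical, $\beta$ maps this dual isomorphically onto $\Omega_2$. For the generators, $\beta(D_{\varphi/\eta},\cdot)$ lies in $\Omega_2$ by Lemma \ref{lem:higgs}. The last assertion follows from \eqref{eq:iso}.
\end{proof}

\begin{lem}\label{lem:glue}
Let $Z$ and $Z'$ be components of $Z_\lambda$ and $Z_\mu$, lying over $(X_1,X_2)$ and $(X_2,X_3)$. Let $Z''$ be the corresponding component of $Z_{\lambda+\mu}$. Let $v,v'$ be critical valuations of $k(Z),k(Z')$ which agree on $k(X_2)$. Then they have a common critical extension to $k(Z'')$. It is monomial over $k(Z)$ in a transcendence basis of $k(Z')$ over $k(X_2)$.
\end{lem}
\begin{proof}
Write $K,K',K'',K_2$ for the four fields. By Lemma \ref{lem:A} (ii), $v'$ is monomial on $K_2(f')$, where $f'=(f'_j)$ and the $\dlog f'_j$ form a basis of $\Omega'_1$. Give $K(f')$ the monomial valuation extending $v$ with the same values on the $f'_j$. Since $K/K_2$ is a regular extension, $K''=K(f')\otimes_{K_2(f')}K'$. The extensions of a valuation to an algebraic closure are conjugate, so $K''$ has a valuation extending those of both factors.

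By Lemma \ref{lem:A} (ii), the logarithmic forms of $K''$ are generated by those of $K$ and the $\dlog f'_j$. Hence $\Omega''_1$ is free, with determinant $\det\Omega_1\otimes\det\Omega'_1$.

The logarithmic forms of $K$ are in turn generated by those of $K_2$ and by forms $\dlog f_j$ giving a basis of $\Omega_2$. Hence $\Omega''_2$ is free, with determinant $\det\Omega_2\otimes\det\Omega'_2$. We conclude by Lemma \ref{lem:conv}.
\end{proof}

\subsection{}\label{3.3}
We extend $v$ to $L(C)$ as the Gauss valuation. On $k(C)\otimes_kL$ it is the least valuation of the coordinates in a $k$-basis of $k(C)$. Let $\RR$ be its ring.

Fix $x\in\supp\lambda$, with coordinate $t\in k(C)$. We say that $w\in C(L)$ is \emph{near} $x$ if it reduces to $x$ modulo $\mm$. We recall some standard facts.
\begin{itemize}
\item An element of $\RR$ with no pole near $x$ has its Taylor series in $\OO[[t]]$. This series reduces to the Taylor series of its reduction.
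\item If this reduction is not zero, its order at $x$ is the number of zeros near $x$.
\item The poles near $x$ can be removed by multiplying by a polynomial in $\OO[t]$ which reduces to a power of $t$.
\end{itemize}

\begin{lem}\label{lem:zeros}
Let $U$ be an irreducible representation of $G$, with lowest weight $-\zeta$ and lowest weight vector $\varepsilon$. There is a constant $c$, depending only on $U$, $\supp\lambda$ and the frames $e,e'$, with the following property. For every critical $v$, the line $L(C)\gamma\varepsilon$ contains a vector $\sigma\in U\otimes\RR$ with no pole near $x$, whose reduction has order at most $c$ at $x$.
\end{lem}

The point is that $c$ does not depend on the size of the $\lambda_x$.

\begin{proof}
Let $\ell$ be the coordinate along $\varepsilon$ in a weight basis, and put $\Delta_\zeta(\gamma)=\ell(\gamma\varepsilon)$. For $w\in C(L)$, let $\nu_w$ be the sum of the dominant coweights giving the relative positions of $(e,e_w)$ and of $(e'_w,e')$, where $e_w,e'_w$ are regular frames. The entries of $\gamma$ on $U$ have a pole of order at most $\langle\zeta,\lambda_w+\nu_w\rangle$ at $w$. So the divisor
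\[
\mathfrak{d}(\zeta)=\operatorname{div}\Delta_\zeta(\gamma)+\langle\zeta,\lambda+\nu\rangle
\]
is effective. It is additive in $\zeta$. We take
\[
\sigma=a\prod_{w\text{ near }x}(t-t(w))^{\langle\zeta,\lambda_w+\nu_w\rangle}\,\gamma\varepsilon,
\]
where $a\in L^\times$ is chosen so that $\sigma$ lies in $U\otimes\RR$ and has non-zero reduction.

We may assume that $\ell(\sigma)$ has non-zero reduction. Indeed, fix $f\in k(C)^\times$ which vanishes on $S$ and is regular on $\supp\lambda$. The $N^-$-translates of $\ell$ span $U^*$. So for general $\xi\in\mathfrak{n}^-(k)$, the function $\ell(\exp(f\xi)\sigma)$ has non-zero reduction. We then replace $e$ by $e\exp(-f\xi)$. This changes $\nu$ by an amount bounded independently of $\xi$, and only away from $x$. It does not change the order of the reduction of $\sigma$.

Now reduce \eqref{eq:log} modulo $\mm$. The left side has rank $r$, as $v$ is critical. The first sum has rank at most $|S|\dim T$. Each term of the second sum has rank at most $2$. It vanishes if $w$ is near $x$, because then $w^*\eta\in\mm\dlog t(w)$. Hence at least $(r-|S|\dim T)/2$ points of $I$ are not near $x$.

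A point of $I$ outside $\supp\nu$ has multiplicity at least $2$ in $\mathfrak{d}(2\rho)$. Indeed, $\Delta_{2\rho}$ vanishes off the big cell and is a square on the simply connected cover of $G$. On the other hand,
\[
\deg\mathfrak{d}(2\rho)=r+\sum_w\langle2\rho,\nu_w\rangle.
\]
So the part of $\mathfrak{d}(2\rho)$ near $x$ has degree at most
\[
|S|\dim T+2|\supp\nu|+\sum_w\langle2\rho,\nu_w\rangle.
\]
If $2j\rho-\zeta$ is dominant, then $\mathfrak{d}(\zeta)\leq j\,\mathfrak{d}(2\rho)$. This bounds the number of zeros of $\ell(\sigma)$ near $x$, which is the order of its reduction.
\end{proof}

\subsection{}\label{3.4}
\begin{pr}\label{pr:ends}
A critical valuation is trivial on $L_1$ and on $L_2$.
\end{pr}
\begin{proof}
By symmetry it suffices to treat $L_1$. Suppose that $v$ is not trivial on $L_1$, and put $\RR_1=\RR\cap L_1(C)$. We first show that
\begin{equation}\label{eq:all}
\RR_1\lie_v=\g\otimes L_1(C).
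\end{equation}
Let $\mathcal{E}$ be the associative $\RR_1$-algebra generated by $\ad\lie_v$. By Proposition \ref{pr:gen} and Burnside's theorem, it spans $\operatorname{End}(\g)\otimes L_1(C)$. So it contains $a\operatorname{End}(\g)\otimes\RR_1$ for some $a\neq0$. By Proposition \ref{pr:proper} (ii), it contains an element with unbounded powers. Multiplying these powers on both sides by $a\operatorname{End}(\g)\otimes\RR_1$, we see that $\mathcal{E}$ is the whole matrix algebra. As $\RR_1\lie_v$ is a non-zero $\mathcal{E}$-module, \eqref{eq:all} follows.

Choose a non-zero $\varpi\in\mm\cap L_1$ and a basis $(\xi_i)$ of $\g(k)$. By \eqref{eq:all} and paragraph \ref{3.3}, there are finite sums
\begin{equation}\label{eq:xi}
\varpi^{-1}P(t)\,\xi_i=\sum_jr_{ij}A_j,\qquad A_j\in\lie_v,\quad r_{ij}\in\OO_1[[t]],
\end{equation}
where $P\in\OO_1[t]$ reduces to a power $t^b$.

Next we lengthen the correspondence. Apply Lemma \ref{lem:glue} to $Z$ and its transpose, and repeat. For every $n$ we obtain a critical valuation on the component of $Z_\mu$ over $(X_1,X_1)$, where $\mu=2^n(\lambda+\lambda^*)$. We extend it to the algebraic closure so that it induces the given valuation on $L_1$. We use the frame $e$ at both ends, and keep the notation $L,\OO,\gamma$ for this component. Neither $\lie_v$ nor \eqref{eq:xi} depends on $n$.

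Let $\alpha$ be a simple root with $\langle\alpha,\lambda_x\rangle>0$, and put $m=\langle\alpha,\mu_x\rangle\geq2^n$. Let $\zeta$ be a positive multiple of the fundamental weight attached to $\alpha$ which is a character of $T$. Lemma \ref{lem:zeros} gives a vector $\sigma$, and a constant $c$ independent of $n$.

At $x$, write $\gamma=ht^{\mu_x}h'$ with $h,h'\in G(L[[t]])$. Every weight of $U$ other than $-\zeta$ is $\geq-\zeta+\alpha$. So modulo $t^m$ the vector $\sigma$ lies in $L[[t]]h\varepsilon$, and this line is preserved by $\pp_1\cap\pp_2$. Moreover $D_Ah\,h^{-1}\equiv A$ modulo $\pp_1\cap\pp_2$. Hence
\[
A\sigma\wedge\sigma\equiv D_A\sigma\wedge\sigma\pmod{t^m}.
\]
For $A\in\lie_v$, the right side has its coefficients in $\OO$, by Lemma \ref{lem:monotone}. By \eqref{eq:xi}, the reduction $\bar\sigma$ therefore satisfies
\[
t^b\,\xi_i\bar\sigma\wedge\bar\sigma\equiv0\pmod{t^m}\qquad\text{for all }i.
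\]
Take $n$ such that $m>b+2c$. Then the leading coefficient of $\bar\sigma$ spans a $\g$-stable line in the non-trivial irreducible representation $U$. This is absurd.
\end{proof}

\subsection{}\label{3.5}
\begin{proof}[Proof of Theorem \ref{th:critical}]
Let $v$ be critical. It is trivial on $L_1$ and $L_2$, so $\lie_v=\lie$. We first prove that $\gamma\in G(\RR)$.

Let $\lie'$ be the kernel of $A\mapsto D_A$ on $\lie$. It is an ideal of finite codimension. By Proposition \ref{pr:gen} it is not zero, and so it spans the simple Lie algebra $\g\otimes L_1(C)$.

Let $m\geq1$. By Lemma \ref{lem:glue}, we combine $v$ with the trivial valuation on the component of $Z_{m\rho^\vee x}$ starting from $X_2$. The frame $e'$ identifies the new fibre with $\Gr^{m\rho^\vee}$. The resulting critical valuation is trivial on $L_2(\Gr^{m\rho^\vee})$ and monomial over $L$. It is therefore the Gauss valuation of $L(\Gr^{m\rho^\vee})$.

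For $A\in\lie'$, the corresponding derivation of this field is monotone by Lemma \ref{lem:monotone}. It kills $L$, and it is the infinitesimal action of $\Ad(\gamma^{-1})A\in\g\otimes L[[t]]$. The action of $\g\otimes k[[t]]$ on $\Gr^{m\rho^\vee}$ is defined over $k$, and its kernel lies in $t^m\g\otimes k[[t]]$. Hence $\Ad(\gamma^{-1})A$ has its coefficients in $\OO$ modulo $t^m$.

As $m$ is arbitrary, paragraph \ref{3.3} gives $\Ad(\gamma^{-1})A\in\g\otimes\RR$. Since $\lie'$ spans and $L_1(C)\subset\RR$, the matrix $\Ad(\gamma^{-1})$ has its entries in $\RR$. Its determinant is $1$, so $\gamma\in G(\RR)$.

By properness, the modification of $E_1$ extends to an $\OO$-point of the closure of $\prod\Gr^{\lambda_x}$. This gives a bundle on $C_\OO$ with generic fibre $E_2\otimes L$. Its identification with $E_2\otimes_{L_2}\OO$ extends to the generic point of the special fibre, because $\gamma\in G(\RR)$. So it extends to all of $C_\OO$. Thus $v$ has a centre on the closed Hecke correspondence $\bar Z$, and this centre lies over the generic points of $X_1$ and $X_2$.

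By \ref{1.1} (b), the two relative dualizing sheaves of $\bar Z$ are invertible, and $\kappa$ extends to a section of their product. Their local sections pull back to regular relative forms on a resolution of $\bar Z$. Hence
\[
\kappa\in\textstyle\bigwedge^r\Omega_1^\circ\otimes\bigwedge^r\Omega_2^\circ,
\]
where $\Omega_i^\circ\subset\Omega_i$ is generated by the $df$, $f\in\OO$. As $v$ is critical, this forces $\Omega_1^\circ=\Omega_1$. By Lemma \ref{lem:A} (iii), $v$ is trivial.
\end{proof}

\section{Compactness and admissibility}\label{s4}

\subsection{}\label{4.1}
Let $\lambda\neq0$ be a dominant divisor defined over $F$, and let $Z$ be a component of $Z_\lambda$.

\begin{pr}\label{pr:schur}
Let $a_1,\dots,a_m\in F(Z)$, and put $\|z\|=\max(1,|a_1(z)|,\dots,|a_m(z)|)$. There are $\delta>0$ and finitely many non-negative densities $\rho_{j,1},\rho_{j,2}$ along the fibres of $p_1,p_2$, with essentially bounded fibre integrals, such that almost everywhere on $Z(F)$
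\begin{equation}\label{eq:schur}
|\kappa|^{1/2}\leq\|z\|^{-\delta}\sum_j(\rho_{j,1}\,\rho_{j,2})^{1/2}.
\end{equation}
Consequently, for $R\geq1$, the part of \eqref{eq:H} over $\{\|z\|\geq R\}$ converges absolutely and defines an operator of norm $O(R^{-\delta})$.
\end{pr}
\begin{proof}
Let $\OO'$ be a non-trivial valuation ring of $F(Z)$ containing $F$, of any rank. Let $v$ be its coarsening of rank one, whose maximal ideal $\mm$ is contained in $\OO'$.

By \eqref{eq:int}, $\beta\in Q_1\otimes Q_2$, where $Q_i\subset\Omega_i$ is generated by finitely many forms $\dlog f$. Such a module is free, with a basis made of such forms. So
\[
\kappa=c\,(\dlog f_1\wedge\dots\wedge\dlog f_r)\otimes(\dlog f_{r+1}\wedge\dots\wedge\dlog f_{2r}),
\]
with $v(c)\geq0$. By Theorem \ref{th:critical}, $v$ is not critical. So after enlarging the $Q_i$ we have $v(c)>0$. For a large integer $n$, the functions
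\begin{equation}\label{eq:list}
c^nf_i^{\pm1},\qquad c^na_l,\qquad c^n
\end{equation}
then lie in $\mm$, hence in $\OO'$.

The space of valuation rings of $F(Z)$ over $F$ is quasi-compact. So there are finitely many expressions of $\kappa$ as above such that every valuation ring contains one of the corresponding lists \eqref{eq:list}. Take a projective model of $Z$ on which all these functions are morphisms to $\mathbb{P}^1$. Every point of it is the centre of a valuation, so at every point one of the lists is finite. The set of $F$-points is compact. Hence there is $M$ such that at every $F$-point one of the lists is bounded by $M$.

Put $[f]=\min(|f|,|f|^{-1})$. Where a given list is bounded by $M$, we have
\[
|c|\leq M^{1/n}\Big(\|z\|^{-1}\prod_{i=1}^{2r}[f_i]\Big)^{\epsilon},\qquad\epsilon=\frac{1}{n(2r+1)}.
\]
We take for $\rho_{j,1}$ a constant multiple of
\[
\prod_{i\leq r}[f_i]^\epsilon\cdot|\dlog f_1\wedge\dots\wedge\dlog f_r|,
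\]
and define $\rho_{j,2}$ in the same way. The map $(p_1,f_1,\dots,f_r)$ is generically finite, and $\int_{F^\times}[f]^\epsilon\,d^\times f<\infty$. So the fibre integrals are essentially bounded. This proves \eqref{eq:schur}.

The last assertion follows from the Cauchy--Schwarz inequality:
\[
\Big(\int|p_2^*\Phi|\,|p_1^*\Psi|\,(\rho_{j,1}\rho_{j,2})^{1/2}\Big)^2\leq\int|p_1^*\Psi|^2\rho_{j,1}\cdot\int|p_2^*\Phi|^2\rho_{j,2}.\qedhere
\]
\end{proof}

\begin{theo}\label{th:compact}
For non-zero dominant divisors $\lambda,\mu$ defined over $F$, formula \eqref{eq:H} defines compact operators on $\HH$, and
\[
H_\lambda^*=H_{\lambda^*},\qquad H_\lambda H_\mu=H_{\lambda+\mu}.
\]
In particular these operators commute and are normal. The $j$-th singular value of $H_\lambda$ is $O(j^{-\epsilon})$ for some $\epsilon>0$, so that a power of $H_\lambda$ is of trace class.
\end{theo}
\begin{proof}
Boundedness is the case $R=1$ of Proposition \ref{pr:schur}. The two identities follow from Lemma \ref{lem:conv} and Fubini's theorem. They give $(H_\lambda^*H_\lambda)^n=H_{n(\lambda+\lambda^*)}$. So by Lemma \ref{lem:dom}, it suffices to bound the singular values when each component $Z$ dominates $X_1\times X_2$.

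Let $x$ and $y$ be transcendence bases of $F(X_1)$ and $F(X_2)$. Complete them to a transcendence basis $(x,y,u)$ of $F(Z)$, and write $\kappa=a\,(dy\wedge du)\otimes(dx\wedge du)$. Apply Proposition \ref{pr:schur} to the functions $a,x,y,u$.

Consider the part of the operator over $\{\|z\|<R\}$. Its kernel with respect to $|dx|^{1/2}|dy|^{1/2}$ is bounded by a power of $R$, and so is the volume of its support. Its Hilbert--Schmidt norm is therefore $O(R^b)$ for some $b$. Hence the $j$-th singular value of the whole operator is $O(R^{-\delta}+R^bj^{-1/2})$. We take for $R$ a small positive power of $j$.
\end{proof}

\subsection{}\label{4.2}
Until the end of the section we fix a point $s\in S\cap C(F)$. An element of $\HH$ is a section of $|\omega_{\Bun}|^{1/2}$ defined almost everywhere. We need to control it near all points of the stack.

\begin{lem}\label{lem:L1}
Let $\Phi\in\HH$, and let $U\to\Bun$ be a smooth morphism from an $F$-variety. The pullback of $\Phi$ is locally integrable on $U(F)$.
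\end{lem}
\begin{proof}
Let $E$ be the image of a point $u\in U(F)$. The fibre $E_s$ has a $B$-reduction, so it is trivial. Hence $E_x$ is trivial for some $x\in(C\smallsetminus S)(F)$ close to $s$. The rational points of each $\Gr^\mu$ are Zariski dense. So by \ref{1.1} (a), there is an $F$-point $(E',E)$ of some $Z_{\mu x}$ with $E'\in X(F)$.

The variety $U'=p_1^{-1}(X)\subset Z_{\mu x}$ is smooth over $\Bun$ through $p_2$. Since \eqref{eq:H} converges absolutely, $p_2^*\Phi$ is locally integrable on $U'(F)$. The fibre product $U\times_{\Bun}U'$ is smooth over both factors and has an $F$-point above $u$. The lemma follows.
\end{proof}

\subsection{}\label{4.3}
Let $\mathcal{G}$ be the group scheme on $C'=(C\smallsetminus S)\cup\{s\}$ which is $G$ outside $s$ and the Iwahori group scheme at $s$. Its affine Grassmannian is ind-projective over $C'$. The fibre at $x\neq s$ is the affine Grassmannian of $G$, and the fibre at $s$ is the affine flag variety \cite{Ga,Zh}.

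Fix a dominant coweight $\lambda\neq0$, and let $M\to C'$ be the closure of the family of the $\Gr^\lambda$. The fibre $M_s$ is a finite union of Iwahori orbits in one component of the flag variety. Exactly one of these orbits is a point, which we call $o$. Modification of type $o$ at $s$ is an automorphism of $\Bun$.

For large $m$, the smooth group scheme $\mathcal{G}_m$ of $m$-jets of $\mathcal{G}$ acts on $M$. Let $Y\to C'\times X$ be the $\mathcal{G}_m$-torsor of trivializations to order $m$ at $x\in C'$. Modification defines a morphism
\[
q:Y\times_{C'}M\longrightarrow\Bun.
\]
The induced morphism to $\Bun\times M$ is smooth, since for a fixed point of $M$ it amounts to forgetting a level structure.

The bundle $\omega_{\Bun}$ is the determinant of the cohomology of the parabolic adjoint bundle. Hence $q^*\omega_{\Bun}=\omega_X\boxtimes\mathcal{L}$, where $\mathcal{L}$ is the relative determinant of the two adjoint lattices. It is an equivariant line bundle on $M$.

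For $x\neq s$, the section $\kappa$ identifies $\mathcal{L}$ with the square of the canonical bundle of $\Gr^\lambda$. This gives a non-zero positive functional $\mathrm{vol}_x$ on the continuous sections of $|\mathcal{L}|^{1/2}$ over $M_x(F)$. It is invariant under $\mathcal{G}_{m,x}(F)$. It is finite because the singularities of $M_x$ are canonical.

\begin{lem}\label{lem:delta}
A positive Iwahori invariant functional on the continuous sections of $|\mathcal{L}|^{1/2}$ over $M_s(F)$ is supported at $o$.
\end{lem}
\begin{proof}
Consider an orbit of positive dimension. It is homogeneous under the unipotent radical of $\mathcal{G}_{m,s}$. In an invariant trivialization of $\mathcal{L}$, the measure induced on it is therefore a multiple of the invariant measure.

For a suitable simple affine root, the projection to the corresponding partial flag variety fibres this orbit into affine lines. Each line, with coordinate $u$, is an orbit of a one-parameter unipotent subgroup. Its closure is the projective line of Iwahori reductions of a fixed parahoric structure. On this projective line, $\mathcal{L}$ is the canonical bundle, and its invariant sections are the multiples of $du$.

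So along each line, a positive continuous section is bounded below by a positive multiple of $(1+|u|)^{-1}$ in the invariant trivialization. This function is not integrable on $F$. As the functional is finite, the measure on the orbit is zero.
\end{proof}

\begin{theo}\label{th:kernel}
Let $\lambda\neq0$ be a dominant coweight, and let $(x_n)$ be a sequence in $(C\smallsetminus S)(F)$ tending to $s$. Then $\bigcap_n\ker H_\lambda(x_n)=\{0\}$.
\end{theo}
\begin{proof}
Let $\Phi$ lie in the intersection. Let $\psi$ be a smooth compactly supported density along the fibres of $Y(F)\to(C'\times X)(F)$, with values in $|\omega_X|^{1/2}$. Its fibre integral is a family $\psi_x$ of half-densities on $X(F)$. For $z\in M_x(F)$, put
\[
P(z)=\int_{Y_x(F)}\psi(y)\,\Phi(q(y,z))\ \in\ |\mathcal{L}_z|^{1/2}.
\]
Using a partition of unity and the smoothness of $q$, we may write $P(z)$ as a finite sum of integrals of $\Phi$ over charts $U(F)$ of $\Bun$. The integrals are taken against compactly supported densities which are jointly continuous on $U(F)\times M(F)$. By Lemma \ref{lem:L1}, $P$ is well defined and continuous. By Fubini's theorem,
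\[
\mathrm{vol}_{x_n}(P)=\int_{X(F)}\psi_{x_n}\cdot H_\lambda(x_n)\Phi=0.
\]

Fix a positive continuous section $P_0$ of $|\mathcal{L}|^{1/2}$. As $M$ is proper over $C'$, a subsequence of $\mathrm{vol}_{x_n}/\mathrm{vol}_{x_n}(P_0)$ converges weakly to a non-zero positive functional on $M_s(F)$. Every element of $\mathcal{G}_{m,s}(F)$ extends to a local analytic section of $\mathcal{G}_m$, so the limit is invariant. By Lemma \ref{lem:delta} it is supported at $o$, and hence $P(o)=0$.

This says that $\psi_s$ pairs to zero with the image of $\Phi$ under an automorphism of $\Bun$. Since $\psi_s$ is an arbitrary test half-density, $\Phi=0$.
\end{proof}

Theorems \ref{th:compact} and \ref{th:kernel} and the spectral theorem give the admissibility of $\HH$.

\begin{co}
If $S$ contains a rational point, then $\HH$ is the Hilbert sum of the joint eigenspaces of the Hecke operators, and these are finite dimensional.
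\end{co}

\section{Tensor products of tempered representations}\label{s5}

\subsection{}\label{5.1}
In this section $C=\mathbb{P}^1$, $S\subset C(F)$ and $|S|\geq3$. Put $\Gamma=G(F)^S$, and embed $G(F)$ diagonally in $\Gamma$. We consider non-zero dominant divisors $\lambda$, defined over $F$, such that $\sum\lambda_x$ lies in the coroot lattice.

Let $\Sigma_\lambda$ be the variety of rational maps $\gamma:C\dashrightarrow G$ which define a modification of type $\lambda$ between two trivial bundles. Write $\gamma_S\in G^S$ for the restriction of $\gamma$ to $S$. The trivial bundle is the generic bundle of its component, so $\Sigma_\lambda/G$ is open and dense in $\prod\Gr^{\lambda_x}$. Thus $|\kappa|^{1/2}$ and a Haar measure on $G(F)$ give a $G(F)\times G(F)$-invariant measure $d\gamma$ on $\Sigma_\lambda(F)$.

Let $\pi=\bigotimes_{s\in S}\pi_s$ be an irreducible tempered representation of $\Gamma$. For smooth vectors $u,u'$, put
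\[
Q_0(u,u')=\int_{G(F)}\langle\pi(h)u,u'\rangle\,dh,\qquad
Q_\lambda(u,u')=\int_{\Sigma_\lambda(F)}\langle\pi(\gamma_S)u,u'\rangle\,d\gamma.
\]

Let $K$ be a special maximal compact subgroup of $\Gamma$, and let $\Xi$ be the Harish-Chandra function. By \cite{CHH}, $K$-finite vectors of a tempered representation satisfy
\begin{equation}\label{eq:CHH}
|\langle\pi(h)u,u'\rangle|\leq\big(\dim\langle Ku\rangle\,\dim\langle Ku'\rangle\big)^{1/2}\,\|u\|\,\|u'\|\,\Xi(h).
\end{equation}
Summing over $K$-types, we get $|\langle\pi(h)u,u'\rangle|\leq\|u\|_+\|u'\|_+\Xi(h)$ for smooth vectors. Here $\|\cdot\|_+$ is a Hilbert norm obtained by weighting the $K$-types, with polynomial weights if $F$ is archimedean.

Since $|S|\geq3$, the function $\Xi$ is integrable on $G(F)$, so $Q_0$ converges. We shall see that $Q_0$ is positive semi-definite. Let $\HH_\pi$ be the associated Hilbert space. If one of the $\pi_s$ is square integrable, $\HH_\pi$ is the multiplicity space of its dual in the tensor product of the others.

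\subsection{}\label{5.2}
\begin{theo}\label{th:tempered}
The integral $Q_\lambda$ converges absolutely and defines a compact operator $H_{\lambda,\pi}$ on $\HH_\pi$. One has
\[
H_{\lambda,\pi}^*=H_{\lambda^*,\pi},\qquad H_{\lambda,\pi}H_{\mu,\pi}=H_{\lambda+\mu,\pi}.
\]
\end{theo}
\begin{proof}
First let $\pi$ be the representation on half-densities on $(G/B)^S(F)$, and let $u$ be its $K$-fixed unit vector, whose coefficient is $\Xi$. Integration over $G(F)$ takes $u$ to an element $\Phi\in\HH$, with $\|\Phi\|^2=Q_0(u,u)$. By Theorem \ref{th:compact},
\[
\int_{\Sigma_\lambda(F)}\Xi(\gamma_S)\,d\gamma=\langle H_\lambda\Phi,\Phi\rangle<\infty.
\]
This gives absolute convergence for every tempered $\pi$.

Let $a_1,\dots,a_m$ be $G\times G$-invariant rational functions on $\Sigma_\lambda$, defined over $F$. They are also rational functions on $Z$. Let $\chi$ be an invariant measurable function with values in $[0,1]$, supported in $\{\|z\|\geq R\}$. Let $Q_\lambda^\chi$ be the integral $Q_\lambda$ with $\chi$ inserted. We claim that
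\begin{equation}\label{eq:tail}
|Q^\chi_\lambda(u,u')|\leq c\,R^{-\delta}\,Q_0(u,u)^{1/2}\,Q_0(u',u')^{1/2},
\end{equation}
with $c$ and $\delta>0$ independent of $\chi$ and $R\geq1$.

For the regular representation of $\Gamma$, the form $Q_0$ is the scalar product of $L^2(\Gamma/G(F))$, which is the space of half-densities on the neutral component of $\hat X(F)$. The form $Q^\chi_\lambda$ is then the integral \eqref{eq:H} over $\hat Z(F)$, with $\chi$ inserted. The fibres of $\hat Z$ over $\hat X$ are those of $Z$ over $X$. So \eqref{eq:schur} gives \eqref{eq:tail} in this case.

We pass to $\pi$ by weak containment, as in \cite[\S6.2]{SV}. The coefficients of a pair of $K$-finite vectors of $\pi$ are limits of coefficients of pairs of vectors in multiples of the regular representation, with the same $K$-types and bounded norms. By \eqref{eq:CHH}, these are dominated by a multiple of $\Xi$. Dominated convergence gives the positivity of $Q_0$ and \eqref{eq:tail} for $K$-finite vectors, hence for smooth vectors. The case $R=1$ shows that $H_{\lambda,\pi}$ is bounded. The map $\gamma\mapsto\gamma^{-1}$ gives its adjoint.

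For a compact set $\Omega\subset G(F)\backslash\Sigma_\lambda(F)$, choose a bounded measurable section and put $u_\Omega=\int_\Omega\pi(\gamma_S)u\,d\gamma$. Define $u'_{\Omega'}$ likewise for $\mu$. By Lemma \ref{lem:conv}, $Q_0(u_\Omega,u'_{\Omega'})$ is the part of the absolutely convergent integral $Q_{\lambda+\mu^*}(u,u')$ over $\Omega'^{-1}G(F)\Omega$. So $u_\Omega$ converges in $\HH_\pi$ as $\Omega$ grows, and its limit is $H_{\lambda,\pi}u$. It follows that $H_{\mu,\pi}^*H_{\lambda,\pi}=H_{\lambda+\mu^*,\pi}$.

It remains to prove compactness. By Lemma \ref{lem:dom}, we may assume that $\gamma\mapsto\gamma_S$ is dominant. Two generic elements of $G$ have trivial centralizer, so $G\times G$ acts generically freely on $\Sigma_\lambda$. Choose an invariant dense open subset $\Sigma^\circ$ on which $\gamma\mapsto\gamma_S$ is smooth, and which is a $G\times G$-torsor over an affine variety $\Theta$. Let the $a_l$ generate $F[\Theta]$.

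Let $\chi$ be a smooth compactly supported function on $\Theta(F)$, with values in $[0,1]$ and equal to $1$ on $\{\|z\|\leq R\}$. By \eqref{eq:tail} applied to $1-\chi$, it suffices to show that $Q^\chi_\lambda$ defines a compact operator.

Write $\chi$ as the integral over $G(F)\times G(F)$ of a function $\chi_0\in C_c^\infty(\Sigma^\circ(F))$. The direct image of $\chi_0\,d\gamma$ on $\Gamma$ is given by a function $f\in C_c^\infty(\Gamma)$. Let $\pi_+$ be the completion for $\|\cdot\|_+$, and let $\pi_-$ be its antidual. The natural map $j:\pi_+\to\HH_\pi$ is bounded, and the operator defined by $Q_\lambda^\chi$ is $j\,\pi(f)\,j^*$. As $\pi$ is admissible, $\pi(f):\pi_-\to\pi_+$ is compact. The theorem follows.
\end{proof}

\appendix
\section{Logarithmic forms on valued fields}\label{apA}

Let $K$ be a field of characteristic zero with a valuation $v$ trivial on $\mathbb{Q}$, and let $\OO_K$ be its ring. For a subfield $K_0$, let $\Omega^{\log}(K/K_0)\subset\Omega_{K/K_0}$ be the $\OO_K$-module generated by the $\dlog f$. We say that $v$ is \emph{monomial} over $K_0$ in $f_1,\dots,f_r$ if the valuation of a polynomial in the $f_i$ with coefficients in $K_0$ is the least valuation of its terms. Assertion (i) below is known; see \cite[Chapter 6]{GR} and \cite[\S5]{Te}.

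\begin{lem}\label{lem:A}
(i) If $\bar K$ is a valued algebraic closure of $K$, then $\Omega^{\log}(\bar K/K_0)$ is generated by $\Omega^{\log}(K/K_0)$. The same holds for every algebraic extension of $K$.

(ii) Suppose that $K/K_0$ is finitely generated. If $\Omega^{\log}(K/K_0)$ is free, it has a basis $\dlog f_1,\dots,\dlog f_r$, and $v$ is monomial in the $f_i$. If $v$ is monomial in a transcendence basis $(f_i)$, then $\Omega^{\log}(K/\mathbb{Q})$ is generated by $\Omega^{\log}(K_0/\mathbb{Q})$ and the $\dlog f_i$.

(iii) If $v$ is trivial on $K_0$ and $\dlog f\in\OO_K\,d\OO_K$ in $\Omega_{K/K_0}$, then $v(f)=0$.
\end{lem}
\begin{proof}
If $f=\sum c_i$ and $v(f)=\min v(c_i)$, then
\begin{equation}\label{eq:sum}
\dlog f=\sum(c_i/f)\dlog c_i,\qquad v(c_i/f)\geq0.
\end{equation}

(i) The strict henselization of $\OO_K$ is a filtered union of localizations of \'etale algebras, and it has the same value group. So the assertion holds for its fraction field, and we may assume that $K$ is strictly henselian. The residue characteristic is zero. So every finite extension has a basis made of roots of elements of $K$, whose valuations are distinct modulo $v(K^\times)$. We conclude by \eqref{eq:sum}. The case of an intermediate field follows by faithful flatness.

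(ii) The basis exists by Nakayama's lemma. The dual derivations $f_i\,\partial/\partial f_i$ are monotone. Each term of a polynomial $P(f)$ is obtained from $P(f)$ by applying a polynomial in these derivations with rational coefficients. So its valuation is at least $v(P(f))$, and $v$ is monomial. The last assertion follows from \eqref{eq:sum} and (i).

(iii) Suppose that $v(f)>0$ and $\dlog f=\sum a_i\,db_i$ with $a_i,b_i\in\OO_K$. Then $f$ is not a unit in the normalization of $K_0[f,a_i,b_i]$, so it vanishes on a prime divisor. Along this divisor the left side has a pole and the right side is regular, a contradiction. If $v(f)<0$, use $f^{-1}$.
\end{proof}

\section{Polygons of frames}\label{apB}

We keep the notation of paragraph \ref{1.2}. For a polygon of frames $P=(e_0,\dots,e_n)$, with $e_{n+1}=e_0$, put $\theta_i=\theta(e_0,e_i)$ and
\[
\Area(P)(D,D')=\sum_{i=0}^n\Big[\big(\theta_i(D),\theta_{i+1}(D')\big)-\big(\theta_i(D'),\theta_{i+1}(D)\big)\Big].
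\]
For a triangle this is the Polyakov--Wiegmann cocycle. The area does not change if another frame is taken as origin, and it depends only on the quotients $e_i^{-1}e_{i+1}$. It is additive when a polygon is cut along a chord.

\begin{lem}\label{lem:B}
Let $P$ be a polygon of frames at $w$. Suppose that each $e_i^{-1}e_{i+1}$ lies in $G(L[[t]])$, in $B(L((t)))$ or in $B^-(L((t)))$. If $\eta$ is regular at $w$, then for some $y\in L^\times$,
\[
\Res_w\big(\Area(P)\,\eta\big)=w^*\eta\wedge\dlog y.
\]
\end{lem}
\begin{proof}
Let $\mathcal{A}$ be the group generated by the two-forms with values in $L[[t]]$ and by the $\dlog a\wedge\dlog b$, with $a,b\in L((t))^\times$. We first show that $\Area(P)\in\mathcal{A}$.

Through the adjoint representation, we may replace $G$ by $SL_d$, $d\geq3$, with the trace form and the two triangular subgroups. We make three observations.

(1) If all the quotients lie in $SL_d(L[[t]])$, the area has its values in $L[[t]]$.

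(2) If all the quotients are triangular for one ordering of the basis, the trace form sees only their diagonals. The area is then a sum of forms $\dlog a\wedge\dlog b$. It is zero if the quotients are unipotent.

(3) Let $h_{ij}(a)$ be the diagonal matrix with entries $a,a^{-1}$ in places $i,j$. Its usual expression by elementary matrices gives a polygon of area zero, since all the $\theta_i$ are multiples of $da$.

The group $SL_d(L[[t]])$ is generated by elementary matrices. A triangular subgroup is generated by its elementary matrices and the $h_{ij}(a)$. So modulo $\mathcal{A}$, we may suppose that all the quotients of $P$ are elementary.

By (2), the Steinberg relations have area zero. Hence the area defines a homomorphism on the kernel of the map from the Steinberg group $St_d(L((t)))$ to $SL_d(L((t)))$. Over a field, this kernel is generated by the symbols $h_{12}(ab)h_{12}(a)^{-1}h_{12}(b)^{-1}$ \cite[\S9]{Mi}. Their areas lie in $\mathcal{A}$ by (2) and (3).

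It remains to compute the residue of $\eta\,\dlog a\wedge\dlog b$. Write $a=t^ma_0$ and $b=t^nb_0$, where $a_0,b_0$ are units. Since $Dt=-D(z(w))$, this residue is
\[
w^*\eta\wedge\dlog\big(a_0(w)^n/b_0(w)^m\big).\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{BK1} A. Braverman and D. Kazhdan, \emph{Some examples of Hecke algebras for two-dimensional local fields}, Nagoya Math. J. \textbf{184} (2006).
\bibitem{BK2} A. Braverman and D. Kazhdan, \emph{Automorphic functions on moduli spaces of bundles on curves over local fields: a survey}, Proc. ICM 2022; arXiv:2112.08139.
\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988).
\bibitem{DS} V. Drinfeld and C. Simpson, \emph{$B$-structures on $G$-bundles and local triviality}, Math. Res. Lett. \textbf{2} (1995).
\bibitem{EFK1} P. Etingof, E. Frenkel and D. Kazhdan, \emph{Hecke operators and analytic Langlands correspondence for curves over local fields}, Duke Math. J. \textbf{172} (2023), 2015--2071.
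\bibitem{EFK2} P. Etingof, E. Frenkel and D. Kazhdan, \emph{Analytic Langlands correspondence for $PGL_2$ on $\mathbb{P}^1$ with parabolic structures over local fields}, arXiv:2106.05243.
\bibitem{EFK3} P. Etingof, E. Frenkel and D. Kazhdan, \emph{A general framework for the analytic Langlands correspondence}, arXiv:2311.03743.
\bibitem{Fa} G. Faltings, \emph{Algebraic loop groups and moduli spaces of bundles}, J. Eur. Math. Soc. \textbf{5} (2003).
\bibitem{GR} O. Gabber and L. Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.
\bibitem{Ga} D. Gaitsgory, \emph{Construction of central elements in the affine Hecke algebra via nearby cycles}, Invent. Math. \textbf{144} (2001).
\bibitem{Gi} V. Ginzburg, \emph{The global nilpotent variety is Lagrangian}, Duke Math. J. \textbf{109} (2001).
\bibitem{KP} D. Kazhdan and A. Polishchuk, \emph{$L^2$-property for algebraic stacks over local non-archimedean fields}, arXiv:2601.14557.
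\bibitem{Kl} D. Klyuev, \emph{Analytic Langlands correspondence for $PGL_2(\mathbb{C})$ on a genus one curve with parabolic structures}, arXiv:2311.13030.
\bibitem{KW} D. Klyuev and A. Wang, \emph{On the analytic Langlands correspondence for $PGL_2$ in genus $0$ with wild ramification}, arXiv:2312.01030.
\bibitem{Ko} M. Kontsevich, \emph{Notes on motives in finite characteristic}, in Algebra, Arithmetic, and Geometry, vol. II, Birkh\"auser, 2009.
\bibitem{La} G. Laumon, \emph{Un analogue global du c\^one nilpotent}, Duke Math. J. \textbf{57} (1988).
\bibitem{MT} K. Maktouf and P. Torasso, \emph{Restriction of the metaplectic representation over a $p$-adic field to an anisotropic torus}, arXiv preprint, December 2025.
\bibitem{Mi} J. Milnor, \emph{Introduction to algebraic $K$-theory}, Ann. of Math. Studies 72, Princeton, 1971.
\bibitem{PP} C. Pauly and A. Pe\'on-Nieto, \emph{Very stable bundles and properness of the Hitchin map}, Geom. Dedicata \textbf{198} (2019).
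\bibitem{SV} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque \textbf{396} (2017).
\bibitem{Sk} E. Sklyanin, \emph{Separation of variables: new trends}, Progr. Theoret. Phys. Suppl. \textbf{118} (1995).
\bibitem{Te} M. Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, arXiv:1410.3079.
\bibitem{Zh} X. Zhu, \emph{On the coherence conjecture of Pappas and Rapoport}, Ann. of Math. \textbf{180} (2014).
\end{thebibliography}

\end{document}
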